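\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}

\title{Finite-time blowup for the two-dimensional full compressible Navier--Stokes system with constant coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
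We prove that strong solutions of the two-dimensional full compressible Navier--Stokes equations for an ideal gas, with constant viscosities and positive constant heat conductivity, can blow up in finite time. The result holds when the adiabatic exponent is close to one, the heat conductivity is small compared with the shear viscosity, and the bulk viscosity is zero or small compared with the heat conductivity. The initial data are radially symmetric and have any prescribed mass and energy. The initial density vanishes only at the origin and at infinity. The density, the velocity and the temperature all become unbounded. The singularity is produced by an infinite sequence of collisions between concentric rings of gas.
\end{abstract}

\noindent\textbf{Keywords:} Full compressible Navier--Stokes system, two-dimensional Cauchy problem, large data, finite-time blowup, vacuum.

\section{Introduction}
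A viscous and heat-conducting ideal gas in the plane is governed by
\begin{equation}\label{eq:fns}
\left\{
\begin{aligned}
&\rho_t+\Div(\rho u)=0,\\
&(\rho u)_t+\Div(\rho u\otimes u)+\nabla P=\mu\Delta u+(\mu+\lambda)\nabla\Div u,\\
&c_v\big[(\rho\theta)_t+\Div(\rho\theta u)\big]+P\Div u=\kappa\Delta\theta+2\mu|D(u)|^2+\lambda(\Div u)^2 .
\end{aligned}\right.
\end{equation}
The unknowns are the density $\rho\ge0$, the velocity $u$ and the temperature $\theta\ge0$. The pressure is $P=\rho\theta$, and $D(u)$ is the symmetric part of $\nabla u$. The coefficients are constants with
\[
\mu>0,\qquad \mu+\lambda\ge0,\qquad \kappa>0,\qquad c_v>0,
\]
and the adiabatic exponent is $\gamma=1+1/c_v$. We study the Cauchy problem
\begin{equation}\label{eq:initial}
(\rho,u,\theta)(x,0)=(\rho_0,u_0,\theta_0)(x),\qquad x\in\R^2,
\end{equation}
for a gas of finite mass.

Local solutions of the full system go back to Nash~\cite{Nash}, and to Cho and Kim~\cite{ChoKim} when vacuum is present. In one dimension, Kazhikhov and Shelukhin~\cite{KS} showed that solutions with large data are global. In three dimensions, global regularity is known under smallness assumptions; see Matsumura and Nishida~\cite{MN} and Huang and Li~\cite{HL}. In the plane with vacuum at infinity, Li and Xin~\cite{LX} treated barotropic flows of small energy. For \eqref{eq:fns}--\eqref{eq:initial}, Wang~\cite{Wang} obtained local strong solutions and a blowup criterion. Recently Fan, Song and Wang~\cite{FSW} proved that these solutions are global when the initial energy is small. This leaves the question whether any smallness is needed.

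The large-data results in two dimensions do not answer this question. Radial solutions are globally smooth outside a ball, by Jiang~\cite{Jiang}, whereas the global solutions constructed in domains containing the origin are weak solutions \cite{HJ,JJY,CHZ}. Global strong solutions exist if the bulk viscosity grows with the density. This was discovered by Vaigant and Kazhikhov~\cite{VK} for barotropic flows. Lei and Song~\cite{LS} recently proved such a result for the full system with a temperature-dependent conductivity.

In the other direction, the blowup theorems of Xin~\cite{Xin} and Xin and Yan~\cite{XY} concern the case $\kappa=0$. Merle, Rapha\"el, Rodnianski and Szeftel~\cite{MRRS} constructed imploding solutions of the three-dimensional barotropic equations (see also~\cite{BCG}), and Gu and Huang~\cite{GH} have just extended this to the three-dimensional full system. These constructions perturb a self-similar Euler flow whose Reynolds number tends to infinity. For the planar profiles of \cite{MRRS} the Reynolds number tends to zero, so the method does not apply to them. To our knowledge, it has remained open whether a strong solution of \eqref{eq:fns} in $\R^2$ can break down, for any choice of the constants.

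In this paper we show that it can. We work in the class of solutions used in \cite{Wang,FSW}, with one particular choice of the exponents there. Put $\bar x=(e+|x|^2)^{1/2}\log^2(e+|x|^2)$.

\begin{definition}
A strong solution on $[0,T]$ is a triple $(\rho\ge0,u,\theta\ge0)$ which satisfies \eqref{eq:fns} almost everywhere and has the regularity
\begin{equation}\label{eq:class}
\left\{
\begin{aligned}
&\rho\in C([0,T];L^1\cap H^1\cap W^{1,4}),\quad \bar x^{5/4}\rho\in L^\infty(0,T;L^1\cap H^1\cap W^{1,4}),\\
&\nabla u\in L^\infty(0,T;H^1)\cap L^2(0,T;W^{1,4}),\\
&\nabla\theta,\ \sqrt t\,\nabla^2\theta\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1),\\
&\sqrt\rho u,\ \sqrt\rho\theta,\ \sqrt\rho u_t,\ \sqrt{t\rho}\,\theta_t,\ \bar x^{5/16}\nabla u\in L^\infty(0,T;L^2),\\
&\nabla u_t,\ \sqrt\rho\theta_t,\ \sqrt t\,\nabla\theta_t\in L^2(0,T;L^2).
\end{aligned}\right.
\end{equation}
\end{definition}

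\begin{theorem}\label{thm:main}
Let $\ell\ge2$ be an integer. There is $c_*=c_*(\ell)$ such that for every $c_v\ge c_*$ there is $\eps_0=\eps_0(c_v)>0$ with the following property. Suppose that
\begin{equation}\label{eq:coeff}
0<\kappa\le\eps_0\mu,\qquad 0\le\mu+\lambda\le\eps_0\kappa .
\end{equation}
Then, for any $M_0,E_0>0$, there are radially symmetric initial data with
\[
\int_{\R^2}\rho_0\dd x=M_0,\qquad \int_{\R^2}\rho_0\big(\tfrac12|u_0|^2+c_v\theta_0\big)\dd x=E_0
\]
such that the following statements hold.
\begin{enumerate}
\item[(i)] $\rho_0\in C^\ell(\R^2)$ is smooth and positive for $x\ne0$, and is a constant multiple of $|x|^{-7/2}$ for large $|x|$. Moreover $u_0\in C_c^\infty(\R^2)$, and $\theta_0$ is a positive constant.
\item[(ii)] The unique strong solution of \eqref{eq:fns}--\eqref{eq:initial} has a finite maximal time $T_*$, and
\[
\lim_{t\to T_*}\|\rho(t)\|_\infty=\lim_{t\to T_*}\|u(t)\|_\infty=\limsup_{t\to T_*}\|\theta(t)\|_\infty=\infty .
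\]
\item[(iii)] There is $C>0$ such that, for $0\le t<T_*$, we have $\rho(x,t)\le C|x|^{-2}$ and
\[
\|\rho(t)\|_\infty\ge\frac{1}{C(T_*-t)^{1-1/\ell}},\qquad
\frac1{C(T_*-t)}\le\|\rho(t)\|_\infty\|u(t)\|_\infty^2\le\frac C{T_*-t}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
These data satisfy all hypotheses of \cite[Theorem~1.1]{FSW} except the smallness of the energy. Hence that hypothesis cannot be removed. Since $E_0$ is arbitrary, the threshold also cannot be chosen to depend only on the mass and the coefficients.
\end{remark}

\begin{remark}
For fixed $c_v$, the set \eqref{eq:coeff} has nonempty interior and includes the Stokes relation $\mu+\lambda=0$. The proof uses the restrictions on the coefficients and the vanishing of $\rho_0$ at the origin. We make no claim for other coefficients or for strictly positive densities, and we do not claim that the blowup is stable.
\end{remark}

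We now describe the construction. The gas is arranged in infinitely many thin, cold, concentric rings, separated by very light gas. The masses of the rings decrease geometrically toward the origin. Suppose that one ring moves inward. It drags all the lighter rings with it through the viscosity, and so compresses its interior almost uniformly by a large factor. The next ring has some inertia and lags slightly behind, so the moving ring catches up with it just before reaching the origin. The light gas between the two is heated and acts as an elastic cushion. The lighter ring therefore leaves with twice the speed of the heavier one. After rescaling, the original configuration is reproduced, and the process repeats.

The doubling of the speed divides the rescaled temperature by four at each step. If $\gamma$ is close to one and the bulk viscosity is small, this outweighs the heating of the interior by compression. The pressure then never stops the collapse.

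The proof has three parts. First, for infinitely thin rings the motion is described by an infinite system of ordinary differential equations, which we solve asymptotically for large $c_v$. Second, we show that the Navier--Stokes flow follows this system with errors that are uniform over infinitely many steps. The difficulty is that heat conduction, however small $\kappa$ is, dominates near the origin. We deal with it by a weighted $L^p$ functional of the temperature which contracts under the rescaling (Lemma~\ref{lem:temp}). Third, the repetition has one unstable direction, which we remove by adjusting the amplitude of $u_0$.

The idea that alternating heavy and light layers can concentrate energy comes from the physical literature on inviscid shock waves; see Zababakhin~\cite{Z} and \cite{KKR}. The scheme of a configuration which reproduces itself at a smaller scale is in the spirit of Tao~\cite{Tao}. We also use the effective viscous flux of Hoff~\cite{Hoff}, and its evolution equation in Lagrangian coordinates, as in the one-dimensional work of Li~\cite{Li}.

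Section~\ref{sec:two} contains the local theory and the Lagrangian equations. The system of rings is analyzed in Section~\ref{sec:three}, and the Navier--Stokes flow in Section~\ref{sec:four}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:five}. Appendix~\ref{app} gives the continuous dependence on the data that is used there.

\section{Preliminaries}\label{sec:two}
We use the following local existence result and blowup criterion from \cite[Theorems~1.1 and~1.2]{Wang}; see also \cite[Remark~1.1]{FSW}.

\begin{lemma}\label{lem:local}
Let $\rho_0,\theta_0\ge0$, $\rho_0\not\equiv0$, $\bar x^{5/4}\rho_0\in L^1\cap H^1\cap W^{1,4}$, $\nabla u_0\in H^1$ and $\sqrt{\rho_0}u_0,\sqrt{\rho_0}\theta_0,\nabla\theta_0\in L^2$. Assume that
\[
-\mu\Delta u_0-(\mu+\lambda)\nabla\Div u_0+\nabla(\rho_0\theta_0)\in\sqrt{\rho_0}\,L^2 .
\]
Then \eqref{eq:fns}--\eqref{eq:initial} has a unique strong solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, then $\int_0^{T_*}\|\Div u\|_\infty\dd t=\infty$.
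\end{lemma}

Dividing $\rho,\mu,\lambda,\kappa$ by $2\mu+\lambda$, we assume from now on that
\[
2\mu+\lambda=1,\qquad 0<\kappa\le\eps_0,\qquad 0\le\zeta:=\mu+\lambda\le\eps_0\kappa .
\]
For any $\tau,V>0$, the system is invariant under the change of units
\begin{equation}\label{eq:scaling}
(\rho,u,\theta)(x,t)\longmapsto\big(\tau V^2\rho,\ V^{-1}u,\ V^{-2}\theta\big)(\tau Vx,\tau t).
\end{equation}
It divides times and masses by $\tau$, velocities by $V$, and energies by $\tau V^2$.

Let the data be radially symmetric, with $\rho_0>0$ for $x\ne0$. By uniqueness the solution is radially symmetric, and we write $u$ for the radial component of the velocity. We use the mass coordinate $s=\int_0^r\rho\,r'\dd r'\in(0,\bar s)$, where $r=|x|$. From now on $\partial_t$ is taken at fixed $s$. We set
\begin{gather*}
v=\frac1\rho=rr_s,\qquad \xi=\frac{r_s}r=\frac v{r^2},\qquad w=\frac ur,\\
F=\Div u-P,\qquad \Sigma=F-2w .
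\end{gather*}
Note that $v\dd s=r\dd r$ and $\xi^{-1}\theta_s^2\dd s=|\nabla\theta|^2r\dd r$.

\begin{lemma}
A radial strong solution satisfies
\begin{gather}
r_t=u,\qquad v_t=(ru)_s=vF+\theta,\qquad u_t=rF_s,\qquad \xi_t=\Sigma\xi+\theta/r^2,\label{eq:lag}\\
c_v\theta_t=\kappa(\theta_s/\xi)_s+v\Sigma^2+(\Sigma-2w)\theta+2\zeta(u^2)_s,\label{eq:theta}\\
(u^2)_s=2w[v(F-w)+\theta],\qquad v\Sigma^2+(\Sigma-2w)\theta=Fv_t-2(u^2)_s,\label{eq:alg}\\
r^2\Sigma=\int_0^s(ru_t-2\theta)\dd s',\qquad F=-\int_s^{\bar s}\frac{u_t}r\dd s' .\label{eq:virial}
\end{gather}
Moreover, $\int(\frac12u^2+c_v\theta)\dd s$ is conserved.
\end{lemma}
\begin{proof}
The flow has no vorticity, so the momentum equation reads $\rho u_t=F_r$. This and the continuity equation give \eqref{eq:lag}. The viscous heating equals $(u_r-w)^2+4\zeta u_rw$, and $u_r-w=\Sigma+P$. This gives \eqref{eq:theta} and \eqref{eq:alg}. Next, $(r^2\Sigma)_s=(r^2F-2ru)_s=ru_t-2\theta$, and the radial function $F\in H^1(\R^2)$ vanishes at infinity. This gives \eqref{eq:virial}.

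By \eqref{eq:class}, $u$ is bounded and tends to zero at infinity, and $\theta=O(\sqrt{\log r})$. The temperature equation gives $|x|^{1/4}\Delta\theta\in L^1$. Since $\nabla\theta\in L^2$, it follows that $r\theta_r=O(r^{-1/4})$. Hence no boundary terms arise in the energy identity, or in the integrations by parts below.
\end{proof}

The next lemma follows from Duhamel's formula and Young's inequality for convolution with $e^{-t/m}$.

\begin{lemma}\label{lem:ode}
Let $m>0$ and $m\dot z+\lambda(t)z=m\varphi_1+\varphi_2$ on $[0,T]$, where $\lambda(t)\ge1$. Then, with norms taken over $[0,T]$,
\begin{align*}
\max\{\|z\|_\infty,m^{-1/2}\|z\|_2\}&\le|z(0)|+\|\varphi_1\|_1+m^{-1/2}\|\varphi_2\|_2,\\
\|z\|_1&\le m\big(|z(0)|+\|\varphi_1\|_1\big)+\|\varphi_2\|_1 .
\end{align*}
\end{lemma}

\section{A Priori Estimates: The System of Rings}\label{sec:three}
We fix the parameters
\begin{equation}\label{eq:par}
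L=\tfrac12\log c_v,\qquad \sigma=L^{-1/2},\qquad q=L^{-10},\qquad \delta=\frac q{2c_v},\qquad m_n=\delta^{n-1},
\end{equation}
and the interval $W=[L-1,L+1]$. We write $n_+=\max\{n,0\}$. In this section $L$ is large and $C$ is an absolute constant. The symbol $o(1)$ refers to $L\to\infty$, uniformly in all other variables.

The ring with index $n\in\mathbb Z$ has mass $m_n$ and radius $a_n(t)>a_{n+1}(t)>0$. The gas between the rings $n$ and $n+1$ has internal energy $c_vH_n(t)\ge0$. With $A_n=(a_n^2-a_{n+1}^2)/2$, we consider the system
\begin{equation}\label{eq:chain}
\left\{
\begin{aligned}
&A_nF_n=\dot A_n-H_n,\qquad m_n\ddot a_n=a_n(F_{n-1}-F_n),\\
&c_v\dot H_n=F_n\dot A_n-2(\dot a_n^2-\dot a_{n+1}^2).
\end{aligned}\right.
\end{equation}
It will arise as a limit of \eqref{eq:fns} in Section~\ref{sec:four}. Put
\begin{gather*}
y_n=\frac{a_{n+1}}{a_n},\qquad z_n=a_n\dot y_n=\dot a_{n+1}-y_n\dot a_n,\qquad h_n=\frac{H_n}{a_n},\\
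f_n=\frac{2(z_n+y_nh_n)}{1-y_n^2},\qquad g_n=\frac{2(y_nz_n+h_n)}{1-y_n^2}.
\end{gather*}
Then $a_nF_n=2\dot a_n-g_n$ and $a_{n+1}F_n=2\dot a_{n+1}-f_n$, and \eqref{eq:chain} becomes
\begin{equation}\label{eq:chain2}
m_n\ddot a_n=g_n-f_{n-1},\qquad
c_v\ddt\big(H_nA_n^{1/c_v}\big)=\frac{2z_n^2}{1-y_n^2}A_n^{1/c_v}.
\end{equation}

The following conditions describe the moment at which ring $0$ has just been struck by ring $-1$.

\begin{definition}
A state $(a_n,\dot a_n,H_n)_n$ is admissible if $\Lambda:=a_0\in W$, $\dot a_0=-1$, $y_{-1}=1-q$, and
\begin{equation}\label{eq:A}
\left\{
\begin{aligned}
&|\dot a_{-1}+\tfrac12|\le\sigma,\quad |\dot a_1|\le\sigma q,\quad |\dot a_n|\le1\ (n\le-2),\\
&|z_n|\le(3/2)^nq^{3/2}\ (n\ge1),\quad |\log(y_n/q)|\le2^{-n}\sigma\ (n\ge0),\\
&\big|\log\tfrac{y_{-2}}{4\delta}\big|\le3\sigma,\quad \big|\log\tfrac{y_n}{2\delta}\big|\le(7-2^{n+3})\sigma\ (n\le-3),\\
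&c_vH_n\le3^nq\,m_{n+1}\ (n\ge0),\quad H_{-1}\le L^2,\quad H_n\le m_n\ (n\le-2).
\end{aligned}\right.
\end{equation}
\end{definition}

Starting from an admissible state, we shall propagate the bounds
\begin{equation}\label{eq:B}
\left\{
\begin{aligned}
&\dot a_0\le-\tfrac34,\quad a_1\ge\tfrac1{10}\delta L,\quad \tfrac14L\le a_{-1}\le2L,\quad |\dot a_n|\le3\cdot2^{n_+},\\
&|\log(y_n/q)|\le2^{-n}\ (n\ge1),\quad \tfrac12q\le y_0\le1-\tfrac14\delta^{c_v},\quad y_{-1}\le1-\tfrac12q,\\
&\delta\le y_{-2}\le5\delta,\quad \delta\le y_n\le2.2\,\delta\ (n\le-3),\\
&c_vH_n\le3^nm_{n+1}\ (n\ge0),\quad H_n\le2m_n\ (n<0).
\end{aligned}\right.
\end{equation}
We do so up to the first time at which
\begin{equation}\label{eq:S}
y_0\le1-q\quad\text{and}\quad\dot a_1\le-1 .
\end{equation}
At that time we put $G=-\dot a_1$ and define the renormalized state by
\begin{equation}\label{eq:ren}
a_n'=\frac{a_{n+1}}{G\delta},\qquad \dot a_n'=\frac{\dot a_{n+1}}G,\qquad H_n'=\frac{H_{n+1}}{G^2\delta},\qquad \Lambda'=a_0' .
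\end{equation}
Norms in this section are taken over the time interval $[0,t^\dagger]$. We set
\[
X_n=\max\{\|z_n\|_\infty,\ m_{n+1}^{-1/2}\|z_n\|_2\}.
\]

\begin{proposition}\label{prop:chain}
Let $L$ be large. Consider a solution of \eqref{eq:chain} on $[0,t^\dagger]$ which starts from an admissible state, satisfies \eqref{eq:B}, and has $\sup_{n\ge1}X_n<\infty$. Assume that \eqref{eq:S} does not hold at any $t<t^\dagger$. Then all inequalities in \eqref{eq:B} are strict on $[0,t^\dagger]$. If \eqref{eq:S} holds at $t^\dagger$, then at this time
\begin{equation}\label{eq:E}
\begin{gathered}
y_0=1-q,\qquad z_0<0,\qquad |G-2|<\tfrac1{50},\qquad t^\dagger>\tfrac12L,\\
\max_{[0,t^\dagger]}c_vH_0>\tfrac14,\qquad \big|\log(\Lambda'/\Lambda)-2(L-\Lambda)\big|<\tfrac1{10}.
\end{gathered}
\end{equation}
If in addition $\Lambda'\in W$, the renormalized state is admissible and satisfies \eqref{eq:A} strictly.
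\end{proposition}

We write $a=a_0$, $b=a_1$, $y=y_0$, $z=z_0$ and $H=H_0$. By continuity we may assume in the proof that
\begin{equation}\label{eq:X}
\|\ddot b\|_1\le4,\qquad b\le2qa+100\,\delta L,
\end{equation}
provided that we improve both inequalities. By \eqref{eq:B}, we have $t^\dagger\le2L$ and $|\log(A_n(t)/A_n(t'))|\le CL=o(c_v)$ for $n\ne0$. Thus \eqref{eq:chain2} gives
\begin{equation}\label{eq:heat}
c_vH_n(t)\le(1+o(1))\Big(c_vH_n(0)+\int_0^t\frac{2z_n^2}{1-y_n^2}\dd t'\Big).
\end{equation}
This also holds for $n=0$ as long as $y\le1-q$.

We first show that the outer rings move almost freely.

\begin{lemma}\label{lem:outer}
We have $|\ddot a_n|\le C\delta$ for $n\le-1$, and
\[
H_n\le(1+o(1))m_n,\qquad |\log(a_n(t)/a_n(0))|\le C(3\delta)^{-n-1}\qquad(n\le-2).
\]
Moreover $H_{-1}\le2L^2$, $y_{-1}\le1-q$, $|f_{-1}|\le CL/q$ and $\|f_{-1}\|_1\le L^3$.
\end{lemma}
\begin{proof}
The bounds on $H_n$ follow from \eqref{eq:heat}. For $n\le-2$, \eqref{eq:B} gives $a_n\ge C^{-1}L(3\delta)^{n+1}$ and $|a_n(t)-a_n(0)|\le6L$. It also gives $|g_n|+|f_{n-1}|\le C(1+m_n/a_n)$. This proves the assertions for $n\le-2$.

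Next, $|f_{-2}|\le C/\delta$ and $|f_{-1}|+|g_{-1}|\le CL/(1-y_{-1})\le CL/q$. Hence $|\ddot a_{-1}|\le C\delta$ and $\dot a_{-1}=-\frac12+o(1)$. Since $\dot a\le-\frac34$, we get $1-y_{-1}\ge q+t/(10L)$. Therefore $\|f_{-1}\|_1\le CL^2\log(1/q)\le L^3$.
\end{proof}

The inner rings follow ring $1$ and keep their relative positions.

\begin{lemma}\label{lem:inner}
For $n\ge1$ we have
\[
|\log(y_n(t)/y_n(0))|\le C2^{-n}/L,\qquad c_vH_n\le(1+o(1))3^nq\,m_{n+1}.
\]
Moreover $X_1\le Cq$, $X_n\le(1+o(1))(3/2)^nq^{3/2}$ for $n\ge2$, and
\[
|g_1|+|g_2|+h_1\le Cq^2,\qquad \|g_1\|_1\le C\delta q^2 .
\]
\end{lemma}
\begin{proof}
Let $n\ge1$. By \eqref{eq:B}, we have $a_n\ge C^{-1}\max\{q^na,q^{n-1}\delta L\}$, $\|1/a\|_1\le CL$ and $\|1/a\|_2\le\delta^{-1/2}$. Hence $h_n\le C(3\delta/q)^n/(c_va)$, and
\[
m_{n+1}^{-1/2}\|h_n\|_2\le\sqrt\delta,\qquad \|h_1\|_1+\|h_2\|_1\le\delta^{3/2},\qquad h_1+h_2\le\sqrt\delta .
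\]
From $\dot z_n=\ddot a_{n+1}-y_n\ddot a_n-z_n\dot a_n/a_n$ we obtain
\[
m_{n+1}\dot z_n+\Big(\frac2{1-y_n^2}+\frac{m_{n+1}\dot a_n}{a_n}\Big)z_n
=g_{n+1}-\frac{2y_nh_n}{1-y_n^2}-m_{n+1}y_n\ddot a_n .
\]
The coefficient of $z_n$ is at least $1$, because $m_{n+1}|\dot a_n|/a_n\le C/L$. We apply Lemma~\ref{lem:ode}. For $n=1$ we take $\varphi_1=-y_1\ddot b$. For $n\ge2$ we take $\varphi_1=0$ and use $m_{n+1}\ddot a_n=\delta(g_n-f_{n-1})$. This gives
\begin{align*}
X_1&\le|z_1(0)|+8q+C\sqrt\delta\,(1+X_2),\\
X_n&\le|z_n(0)|+C\sqrt\delta\,(1+X_{n-1}+X_n+X_{n+1})\qquad(n\ge2).
\end{align*}
Since $\sup_n(2/3)^nX_n$ is finite, it is at most $Cq$. Substituting this back gives the bounds on $X_n$. The bounds on $H_n$, $|g_1|$ and $|g_2|$ follow, using \eqref{eq:heat}.

We also have $\|z_2\|_1\le\sqrt{2L}\,\delta X_2\le\delta$. The second inequality of Lemma~\ref{lem:ode} now gives $\|z_1\|_1\le C\delta q$, and hence $\|g_1\|_1\le C\delta q^2$. Finally, the variation of $\log y_n$ is $\|z_n/a_{n+1}\|_1$. For $n=1$ it is at most $C\|z_1\|_1/(q\delta L)\le C/L$. For $n\ge2$ it is at most $Cq^{-n-1}\delta^{(n-1)/2}X_n\le2^{-n}/L$.
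\end{proof}

We turn to the rings $0$ and $1$. Let $J=az=a\dot b-b\dot a$. Then $\dot y=J/a^2$ and
\begin{equation}\label{eq:J}
\dot J=-\frac{2(1+\delta)(J+yH)}{1-y^2}+2\delta J+E,\qquad E=ag_1+\delta bf_{-1}.
\end{equation}
By \eqref{eq:X} and the last two lemmas, $|E|\le a$ and $\|E\|_1\le C\delta qL^4=o(\delta)$. Put
\begin{equation}\label{eq:bstar}
b_*=q\Lambda e^{-2\Lambda}=2\delta\Lambda e^{2(L-\Lambda)}\in[\tfrac14\delta L,\,15\,\delta L].
\end{equation}
Let $t_1$ be the first time at which $y=1-q$, or $t_1=t^\dagger$ if there is no such time. The next lemma shows that ring $0$ reaches ring $1$ near the radius $b_*$.

\begin{lemma}\label{lem:flight}
On $[0,t_1]$ we have $\dot a=-1+O(\sqrt\delta)$, $t=\Lambda-a+O(\sqrt\delta)$, and
\[
b=(1+o(1))(qa+b_*),\qquad c_vH\le2q,\qquad |\dot b|+\int_0^{t_1}|\ddot b|\dd t\le Cq .
\]
\end{lemma}
\begin{proof}
On this interval $|g_0|\le q^{-2}$, so $|\ddot a|\le2\delta q^{-2}$. This gives the first two assertions. By \eqref{eq:X}, $y\le2q+100\delta L/a$. In particular $y>\frac12$ only during a time $C\delta L$, and
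\[
\int_0^{t_1}\frac y{1-y^2}\dd t\le CqL .
\]
Equation \eqref{eq:J} can be written as
\[
\dot J+\Big(2+\frac{2(1+\delta)y^2}{1-y^2}\Big)J=E-\frac{2(1+\delta)yH}{1-y^2},\qquad J(0)=(1+o(1))q\Lambda .
\]
Since $q\Lambda e^{-2t}=(1+o(1))b_*e^{2a}$, we obtain
\begin{equation}\label{eq:J2}
J=(1+o(1))b_*e^{2a}+o(\delta)+O\big(qL\sup\nolimits_{[0,t_1]}H\big).
\end{equation}
The bound $c_vH\le1$ in \eqref{eq:B} gives $|J|\le Cb_*e^{2a}$. Using $a$ as the variable of integration, we deduce for $j=1,2$ that
\begin{equation}\label{eq:zint}
\int_0^{t_1}\frac{|z|^j}{1-y^2}\dd t\le Cb_*^j\int_{\delta L/10}^\Lambda\frac{e^{2ja}}{a^j}\dd a+\frac{C\delta L}q\le Cq^j .
\end{equation}
By \eqref{eq:heat}, $c_vH\le2q$, that is, $H\le4\delta$. Now \eqref{eq:J2} improves to $J=(1+o(1))b_*e^{2a}$. Therefore
\[
y=y(0)+(1+o(1))b_*\int_a^\Lambda\frac{e^{2a'}}{a'^2}\dd a'=(1+o(1))\Big(q+\frac{b_*}a\Big),
\]
because the integral equals $1/a+O(e^{2\Lambda}/\Lambda^2)$. The last assertion follows from $\ddot b=g_1-f_0$, \eqref{eq:zint} and $\|1/a\|_1\le CL$.
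\end{proof}

We next show that the collision is short and almost elastic.

\begin{lemma}\label{lem:collision}
Suppose that $t_1<t^\dagger$. Then $t^\dagger-t_1\le5qb_*$ and $\|\ddot b\|_1\le3$. On $[t_1,t^\dagger]$ we have
\[
1-q\le y\le1-\tfrac12\delta^{c_v},\qquad z^2+2c_vH=1+O(q),\qquad \dot a=-1+O(\sqrt\delta).
\]
If $y(t^\dagger)=1-q$, then $z=-1+O(qL)$, $\dot b=-2+O(qL)$ and $H\le C\delta L$ at $t^\dagger$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:flight}, $a(t_1)=(1+o(1))b_*$ and $z(t_1)=1+O(q)$. Let $t_2$ be the largest time not exceeding $\min\{t^\dagger,t_1+10qb_*\}$ such that $y\ge1-q$ on $[t_1,t_2]$. We work on this interval, where $a=(1+O(q))a(t_1)$. By \eqref{eq:chain2} and \eqref{eq:J},
\[
\ddt\Big(\frac{J^2}{1+\delta}+2c_va^2H\Big)=\frac{2J(2\delta J+E)}{1+\delta}+4(c_v-1)a\dot aH=O(a).
\]
Hence $z^2+2c_vH=1+O(q)$.

If $|z|\le\frac12$, then $c_vH\ge\frac13$. Thus $H\ge2\delta/(3q)$, which is much larger than $a$, and \eqref{eq:J} gives
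\begin{equation}\label{eq:turn}
\dot J\le-\frac H{1-y^2}\qquad\text{whenever }|z|\le\tfrac12 .
\end{equation}
So $z$ changes sign at most once, and $y$ has at most two intervals of monotonicity. We have $A_0^{1/c_v}=(1+o(1))(1-y^2)^{1/c_v}$, and the second equation in \eqref{eq:chain2} reads
\begin{equation}\label{eq:entropy}
c_v\ddt\big(HA_0^{1/c_v}\big)=\frac{2a|z||\dot y|}{1-y^2}A_0^{1/c_v}.
\end{equation}
Since $\int_{1-q}^1(1-y^2)^{1/c_v-1}\dd y\le c_v$ and $c_va\le CqL$, it follows that
\begin{equation}\label{eq:entropy2}
c_vH\,(1-y^2)^{1/c_v}\le CqL .
\end{equation}

We draw two conclusions. First, if $y\le1-q/2$, then $c_vH\le CqL$ and $|z|=1+O(qL)$. By \eqref{eq:entropy}, the nondecreasing quantity $c_vHA_0^{1/c_v}$ gains at least $a/3$ while $y$ increases from $1-q$ to $1-q/2$. Since $c_vH\le1$, we get $(1-y^2)^{1/c_v}\ge\delta$ throughout.

Second, if $|z|\le\frac12$, then $1-y^2\le e^{-c_v}$, and \eqref{eq:turn} gives $\dot z\le-e^{c_v}/(CL)$. The time spent in $\{|z|\le\frac12\}$ is therefore at most $CLe^{-c_v}$. At all other times $|\dot y|\ge1/(2a)$, and the total variation of $y$ is at most $2q$. Hence $t_2-t_1\le5qb_*$.

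We now estimate the accelerations. The negative part of $f_0$ is at most $2a|\dot y|/(1-y^2)$, whose integral is at most $Cb_*c_v\log(1/\delta)\le CqL^2$. Also $|g_0-f_0|\le C/q$, and
\[
\ddot b-\ddot a=-(1+\delta)f_0+g_1-\delta(g_0-f_0)+\delta f_{-1},\qquad |\dot b-\dot a|\le1+O(q).
\]
Thus $\int_{t_1}^{t_2}|f_0|\dd t\le2+o(1)$. This gives $\int_0^{t_2}|\ddot b|\dd t\le3$ and $\dot a=-1+O(\sqrt\delta)$.

If $y(t_2)=1-q$, then $z$ has changed sign. By \eqref{eq:entropy2}, we then have $H\le C\delta L$, $z=-1+O(qL)$ and $\dot b=z+y\dot a=-2+O(qL)$ at $t_2$. So \eqref{eq:S} holds at $t_2$, and $t_2=t^\dagger$. If $y(t_2)>1-q$, then $t_2=t^\dagger$ by the definition of $t_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Lemmas~\ref{lem:flight} and~\ref{lem:collision} improve \eqref{eq:X} and the bounds in \eqref{eq:B} on $\dot a_0$, $a_1$, $\dot a_1$, $y_0$ and $H_0$. Lemma~\ref{lem:inner} and the relation $\dot a_{n+1}=z_n+y_n\dot a_n$ improve the bounds on the inner rings. Since $t^\dagger\le\Lambda+O(\sqrt\delta)$, Lemma~\ref{lem:outer} gives $\frac12-o(1)\le a_{-1}(t)/a_{-1}(0)\le1$ and improves the remaining bounds.

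Suppose that \eqref{eq:S} holds at $t^\dagger$. Then $t_1<t^\dagger$ and $y(t^\dagger)=1-q$. Hence $G=2+O(qL)$, $t^\dagger=\Lambda+O(\sqrt\delta)$ and, by \eqref{eq:bstar},
\[
\Lambda'=(1+o(1))\frac{b_*}{2\delta}=(1+o(1))\Lambda e^{2(L-\Lambda)} .
\]
At the zero of $z$ we have $c_vH=\frac12+O(q)$. This proves \eqref{eq:E}.

Let $\Lambda'\in W$. We check \eqref{eq:A} for the renormalized state. By Lemma~\ref{lem:inner},
\[
\delta\ddot a_2+\frac{2\dot a_2}{1-y_1^2}=O(q|\dot b|+q^2).
\]
We have $|\dot b|\le Cq$ before $t_1$, and $t^\dagger-t_1\le Cq\delta L$. Hence $|\dot a_2|\le|\dot a_2(0)|+Cq^2L\le Cq^{3/2}$, which gives the bound on $\dot a_1'$. Next, $\dot a_{-1}'=-\frac12+O(qL)$ and $H'_{-1}\le CL$. The other velocities and energies satisfy \eqref{eq:A} by Lemmas~\ref{lem:outer} and~\ref{lem:inner}, because $\frac32/G$ and $3/G^2$ are both $\frac34+o(1)$.

It remains to check the ratios of the radii. Lemma~\ref{lem:outer} gives
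\[
\big|\log\big(2a_{-1}(t^\dagger)/\Lambda\big)\big|\le(2+o(1))\sigma .
\]
Also $a(t^\dagger)=G\delta\Lambda'/(1-q)=2\delta\Lambda(1+o(\sigma))$. Therefore, at $t^\dagger$,
\[
\big|\log\tfrac{y_{-1}}{4\delta}\big|\le(2+o(1))\sigma,\qquad \big|\log\tfrac{y_{-2}}{2\delta}\big|\le(5+o(1))\sigma .
\]
For $n\ge1$ and for $n\le-3$, the change of $\log y_n$ is $o(2^{-|n|}\sigma)$. Since $y_n'=y_{n+1}$, the proof is complete.
\end{proof}

\section{A Priori Estimates: The Navier--Stokes Flow}\label{sec:four}
From now on $c_v$ is large and fixed. We write $X\asymp Y$ if $X/Y$ is bounded above and below by positive constants.

For small $\eta>0$ let $s_n=(1+\eta)m_n/(1-\delta)$. We divide the cell $\cC_n=[s_{n+1},s_n]$ into a gap and a ring,
\[
\cG_n=[s_{n+1},s_{n+1}+\eta m_n],\qquad \cR_n=[s_n-m_n,s_n].
\]
The state of a radial solution is defined by
\begin{equation}\label{eq:state}
a_n^2=\frac1{m_n}\int_{\cR_n}r^2\dd s,\qquad H_n=\int_{\cC_n}\theta\dd s .
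\end{equation}
The quantities $A_n,y_n,z_n$ are defined from $a_n$ as before.

We now choose the initial data. Let $k_0$ be a large integer and let $\bar s=4s_{-k_0}$. Put $y_n^0=q$ for $n\ge0$, $y^0_{-1}=1-q$, $y^0_{-2}=4\delta$, and $y_n^0=2\delta$ for $n\le-3$. Fix $0\le\varphi\in C_c^\infty(0,1)$ with integral one. Fix a smooth $\chi$ with values in $[0,1]$, equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,1]$. Define
\[
\xi_0(s)=\big(1-\chi(s/\bar s)\big)\frac\eta s+\frac{2\chi(s/\bar s)}{3(\bar s-s)}
+\sum_{n\ge-k_0}\frac{\log(\delta^\eta/y_n^0)}{\eta m_n}\,\varphi\Big(\frac{s-s_{n+1}}{\eta m_n}\Big).
\]
Define $r_0$ by $(\log r_0)_s=\xi_0$ and $a_0=L$, and put $\rho_0=1/(r_0^2\xi_0)$. Then $r_0(\delta s)=y_n^0r_0(s)$ on $\cR_n$, so $y_n=y_n^0$. The rings have relative width $O(\eta)$.

For large $|x|$, $\rho_0$ is a multiple of $|x|^{-7/2}$. Near the origin,
\begin{equation}\label{eq:alpha}
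\rho_0(qx)=q^\alpha\rho_0(x),\qquad \alpha=\frac{\log\delta}{\log q}-2 .
\end{equation}
Since $\alpha\to\infty$ as $c_v\to\infty$, we may assume that $\alpha>\ell$. Then $\rho_0\in C^\ell(\R^2)$.

Fix $U\in C_c^\infty(L/2,2L)$ with $U(r)=-r/L$ near $r=L$ and $U(r)=-r/(2L)$ near $r=L/(1-q)$. For a parameter $\Lambda_{k_0}\in W$ we set
\begin{equation}\label{eq:u0}
u_0=V_{k_0}U(r),\qquad V_{k_0}=L/\Lambda_{k_0}.
\end{equation}
Finally, $\theta_0$ is a constant with $0<\theta_0\le\eta/\big(2\bar s(1+\|\rho_0\|_\infty)\big)$. Since $\nabla\rho_0/\sqrt{\rho_0}\in L^2$, these data satisfy the hypotheses of Lemma~\ref{lem:local}.

We divide the evolution into steps $k=k_0,k_0+1,\dots$, starting at times $T_k$, with $T_{k_0}=0$. In step $k$ we measure time from $T_k$ and use the units \eqref{eq:scaling} with $\tau=\tau_k:=\delta^{k-k_0}$ and $V=V_k$. In these units $\bar s=4s_{-k}$. The state \eqref{eq:state} and the conditions \eqref{eq:A} and \eqref{eq:B} are understood for $n\ge-k$. For small $\eta$, step $k_0$ starts from an admissible state with $\Lambda=\Lambda_{k_0}$. Put
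\[
Y(t)=\int vF^2\dd s,\qquad N(t)=\Big(1+\int u_t^2\dd s\Big)^{1/2},
\]
and consider, for a constant $K\ge1$, the additional bound
\begin{equation}\label{eq:Y}
Y(t)+\int_0^tN^2\dd t'\le2K .
\end{equation}

We call step $k$ \emph{complete} if it starts from an admissible state, the solution satisfies \eqref{eq:B} and \eqref{eq:Y} up to a first time $t^\dagger$ at which \eqref{eq:S} holds, and \eqref{eq:E} holds at that time. We then set $T_{k+1}=T_k+\tau_kt^\dagger$ and $V_{k+1}=GV_k$. Step $k+1$ thus starts from the renormalized state \eqref{eq:ren}. Note that $G^2>3.9$.

\begin{proposition}\label{prop:step}
There are $K,\eta,k_0,\eps_0$, depending only on $c_v$, with the following property. Suppose that all steps before step $k$ are complete, and that step $k$ starts from an admissible state. Then step $k$ is complete, and \eqref{eq:B} and \eqref{eq:Y} remain valid for a short time after its end. If $\Lambda'\in W$, then step $k+1$ starts from an admissible state.
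\end{proposition}

In Lemmas~\ref{lem:point}--\ref{lem:cont} we assume the hypotheses of this proposition, and also that \eqref{eq:B} and \eqref{eq:Y} hold on some interval $[0,t^\dagger]$ in step $k$. Then $t^\dagger\le2L$, and the estimates below apply to each of the steps $k_0,\dots,k$.

The constant $C$ now depends only on $c_v$. The constant $C_K$ may also depend on $K$, and $C_\eta$ on $K$ and $\eta$. None of them depends on $k$, $k_0$, $\kappa$, $\zeta$ or $\Lambda_{k_0}$. The parameters will be chosen in the order $K,\eta,k_0,\eps_0$. We put
\[
\psi=\min\{s,1/s\},\qquad \omega=\frac{\sqrt s}r,\qquad \Theta=\int_0^s\theta\dd s',\qquad Y_n=\int_{\cC_n}vF^2\dd s,
\]
and $F^0(t)=F(0,t)$. We define $\beta$ by $\delta^\beta=5\delta$. We call $\{s\ge s_{-k+1}\}$ the exterior region.

We begin with pointwise estimates which follow from \eqref{eq:B} alone.

\begin{lemma}\label{lem:point}
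We have $\omega\le C\psi^{2/5}$, $\omega^2\le C(1+s)^{-\beta}$ and $|\Sigma|\le C\omega N$. Moreover,
\begin{equation}\label{eq:point}
\begin{aligned}
|F-F^0|+|2w-F^0|&\le C\omega N\quad(s\le1),\\
|F|+|w|&\le C\omega N\quad(s\ge1),
\end{aligned}
\end{equation}
and $|F^0|\le CN$, $\big|\int_{t'}^tF^0\big|\le c_v/200$. Finally,
\begin{equation}\label{eq:u}
u^2\le C(9^{|n|}+Y_n)\quad\text{on }\cC_n,\ n>-k .
\end{equation}
In the exterior region, $u^2$ and $\int vw^2\dd s$ are at most $C(9^k+Y)$.
\end{lemma}
\begin{proof}
For $n>-k$ we have $a_{n+1}\le r\le a_{n-1}$ on $\cC_n$, so $r\asymp a_n$ there. By \eqref{eq:B}, the sequence $m_n/a_n^2$ decays with ratio at most $3\delta/q^2$ as $n$ increases from $1$. It decays with ratio at most $5\delta$ as $n$ decreases from $-2$. Since $r$ is increasing in $s$, this gives the bounds on $\omega$, and also
\begin{equation}\label{eq:mono}
\omega(s')\le C\omega(s)\big(\psi(s')/\psi(s)\big)^{2/5}\quad\text{if }s'\le s\le1\text{ or }1\le s\le s' .
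\end{equation}

By \eqref{eq:B}, $\Theta\le C3^{n_+}s$ on $\cC_n$. The total energy divided by $\bar s$ is initially at most $C$, and it is divided by $G^2$ at the end of each step. Hence $\Theta\le Cs$ in the exterior region as well. Thus $\Theta/r^2\le C\omega$ everywhere, and \eqref{eq:virial} gives $|\Sigma|\le C\omega N$. The Cauchy--Schwarz inequality, $F_s=u_t/r$ and \eqref{eq:mono} give the bounds on $F$ and $F^0$. Those on $w$ follow from $2w=F-\Sigma$.

The quotient $\dot a_n/a_n$ is a weighted average of $w$ over $\cR_n$. Hence
\[
\int_{t'}^tF^0=\lim_{n\to\infty}2\log\frac{a_n(t)}{a_n(t')}.
\]
By \eqref{eq:B}, the modulus of this limit is at most $2\log(20/\delta)+4\le c_v/200$.

Finally, $a_n\dot a_n$ is the average of $ru$ over $\cR_n$. By \eqref{eq:lag}, the oscillation of $ru$ on $\cC_n$ is at most $Ca_n\sqrt{Y_n}+H_n$. Since $H_n/a_n\le C3^{|n|}$, we get \eqref{eq:u}. The bounds in the exterior region follow from
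\begin{equation}\label{eq:ru}
ru=\int_0^rF\,r'\dd r'+\Theta
\end{equation}
by the Cauchy--Schwarz and Hardy inequalities.
\end{proof}

We split $\xi=\xi^\flat+\xi^\sharp$, where
\[
\xi^\flat_t=\Sigma\xi^\flat,\qquad \xi^\sharp_t=\Sigma\xi^\sharp+\theta/r^2,
\]
and $\xi^\sharp=0$ at the start of step $k_0$. Both parts are nonnegative. Let $d=\min\{s,\bar s-s\}$.

\begin{lemma}\label{lem:density}
We have $C_\eta^{-1}\le d\,\xi^\flat\le C_\eta$, and $s\,\xi^\flat\le C_K\eta$ on the rings. In particular,
\begin{equation}\label{eq:rho}
\rho\le C_\eta d/r^2\le C_\eta\omega^2 .
\end{equation}
Moreover,
\begin{equation}\label{eq:Sigma}
r^2\Sigma^2+r^2(F^2+w^2)\mathbf 1_{\{s\ge1\}}\le C_\eta\min\{d,\sqrt d\}\,N^2 .
\end{equation}
\end{lemma}
\begin{proof}
The quantities $d\,\xi^\flat$, $s\,\xi^\flat$ and $\int|\Sigma|\dd t$ do not depend on the units. In one step, $\int|\Sigma|\dd t\le C_K\psi^{2/5}$. The mass coordinate of a given particle is divided by $\delta$ from one step to the next. So the sum of these integrals over all steps is at most $C_K$. The bounds on $\xi^\flat$ now follow from those on $\xi_0$, and \eqref{eq:rho} follows from $\rho=1/(r^2\xi)$. The same argument, applied to $w$ in the exterior region, shows that
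\begin{equation}\label{eq:tail}
r\asymp r_1(\bar s/d)^{2/3}\quad\text{for }s\ge\bar s/2,\qquad r_1:=r(\bar s/2,t),
\end{equation}
with constants $C_K$.

For $s\le1$, \eqref{eq:Sigma} is contained in Lemma~\ref{lem:point}. For $s\ge1$, \eqref{eq:mono} and \eqref{eq:rho} give
\[
F^2(s)\le2\int_s^{\bar s}\sqrt v|F|\,|u_t|\,\frac{\sqrt\rho}r\dd s'\le C_\eta N\frac{\sqrt d}{r^2}.
\]
For $1\le s\le\bar s/2$, \eqref{eq:ru} gives $|u|\le\sqrt Y+\Theta/r\le C_Ks^{1/4}$. This proves \eqref{eq:Sigma} for $s\le\bar s/2$.

For $s\ge\bar s/2$, \eqref{eq:virial} also gives $r|F|\le\sqrt d\,N$. Thus $r|F|\le C_\eta d^{j}N$ for $j=\frac14$ and $j=\frac12$. Since $3j/2<1$, \eqref{eq:ru} and \eqref{eq:tail} give
\[
|u|\le C_K\bar s^{1/4}\frac{r_1}r+\frac1r\int_{r_1}^r|F|\,r'\dd r'\le C_\eta d^jN .\qedhere
\]
\end{proof}

The next lemma controls the temperature uniformly in $\kappa$ and in the number of steps. Define $p$ by $\delta^{-1/p}=5/2$, and put $Z=s^{3/4}\xi^\sharp$. Note that $p$ is large.

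\begin{lemma}\label{lem:temp}
If $\eps_0$ is small in terms of $K$ and $\eta$, then
\[
\int(\theta^p+Z^p)\dd s\le C_\eta,\qquad \kappa\int_0^{t^\dagger}\!\!\int(1+s)^{-\beta}\frac{\theta_s^2}\xi\dd s\dd t\le C_\eta .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:alg}, equation \eqref{eq:theta} has the form
\[
c_v\theta_t=\kappa(\theta_s/\xi)_s+\Pi\theta+Q_1+Q_2,
\]
where $\Pi=\Sigma-2(1-2\zeta)w$ and
\[
Q_1=v\Sigma^2+4\zeta vw(F-w)\mathbf 1_{\{s>1\}},\qquad Q_2=4\zeta vw(F-w)\mathbf 1_{\{s\le1\}} .
\]
Let $\phi=(1-2\zeta)\min\{1,1/s\}$. Lemmas~\ref{lem:point} and~\ref{lem:density} give
\begin{equation}\label{eq:coef}
\begin{gathered}
|\Pi+\phi F^0|\le C\psi^{1/4}N,\qquad Z_t\le C\psi^{1/4}(NZ+\theta),\\
|Q_1|\le C_\eta N^2\big(\min\{1,d^{-1/2}\}+\psi^{1/4}Z\big).
\end{gathered}
\end{equation}
For $j\in\{2,p\}$ and a positive weight $\Omega(s,t)$, multiplication by $\Omega\theta^{j-1}$ gives
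\begin{equation}\label{eq:Lj}
\begin{aligned}
&\frac{c_v}j\ddt\int\Omega\theta^j\dd s+\frac\kappa2\int\Omega\theta^{j-2}\frac{\theta_s^2}\xi\dd s\\
&\qquad\le\int\Omega\theta^j\Big(\frac{c_v\Omega_t}{j\Omega}+\Pi+\frac{\kappa\Omega_s^2}{2\xi\Omega^2}\Big)\dd s+\int\Omega\theta^{j-1}(Q_1+Q_2)\dd s .
\end{aligned}
\end{equation}

We first estimate the term with $Q_2$. The disc $\mathbb D=\{s\le1\}$ has mass $2\pi$ and radius $\asymp1$, and $\rho\le C_\eta$ on it. The Sobolev and Poincar\'e inequalities therefore give
\[
\|\theta^{j/2}\|^2_{L^{2j-2}(\mathbb D)}\le C_\eta\int_0^1\Big(\theta^{j-2}\frac{\theta_s^2}\xi+\theta^j\Big)\dd s .
\]
The function $F^2+w^2$ is bounded by $CN^2$. By \eqref{eq:ru} and Hardy's inequality, its norm in $L^1(\mathbb D)$ is at most $C_K$. So its norm in $L^{j/(j-1)}(\mathbb D)$ is at most $C_KN^{2/j}$. By H\"older's and Young's inequalities,
\begin{equation}\label{eq:Q2}
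\int\theta^{j-1}|Q_2|\dd s\le C_\eta\zeta\Big(N^2+\int_0^1\Big(\theta^{j-2}\frac{\theta_s^2}\xi+\theta^j\Big)\dd s\Big).
\end{equation}
Since $\zeta\le\eps_0\kappa$, the gradient term will be absorbed by the left side of \eqref{eq:Lj}.

We now choose the weights. For a constant $K_1\ge1$, let
\begin{gather*}
\tilde\psi=\Big(\psi^{1/4}-\frac1{200KK_1}\Big)_+,\qquad \Gamma(s)=2KK_1\sum_{i\ge1}\tilde\psi(\delta^is),\\
\Omega_2=\exp\Big(-p\Gamma-pK_1\tilde\psi\int_0^tN^2\Big),\qquad \Omega_1=\Omega_2\exp\Big(\frac{p\phi}{c_v}\int_0^tF^0\Big),
\end{gather*}
and put $\mathcal L=\int(\Omega_1\theta^p+\Omega_2Z^p)\dd s$. We have $|\log(\Omega_1/\Omega_2)|\le p/100$.

We compute $p^{-1}\mathcal L'$ from \eqref{eq:Lj} with $\Omega=\Omega_1$ and from \eqref{eq:coef}. The terms containing $\phi F^0$ cancel. By Young's inequality, the terms containing $\psi^{1/4}$ add up to at most
\[
C_\eta N^2\int\psi^{1/4}(\Omega_1\theta^p+\Omega_2Z^p)\dd s,
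\]
where $C_\eta$ does not depend on $K_1$. We take $K_1$ equal to this constant. Together with the time derivative of $\Omega_2$, these terms then contribute at most $N^2\mathcal L/(200K)$.

The weights now lie between $C_\eta^{-1}$ and $C$. They do not depend on $s$ when $s\le(200KK_1)^{-4}$, and $|\partial_s\log\Omega_1|\le C_\eta/s$. Since $1/\xi\le C_\eta s$, the term with $\Omega_s$ in \eqref{eq:Lj} is at most $C_\eta\kappa\mathcal L$. The function $\min\{1,d^{-1/2}\}$ is bounded in $L^p(\mathrm ds)$. Using \eqref{eq:Q2} and Young's inequality, we obtain for small $\eps_0$
\[
\frac1p\mathcal L'\le\frac{N^2}{100K}\mathcal L+C_\eta N^2,\qquad\text{so}\qquad \mathcal L(t)\le e^{p/50}\mathcal L(0)+C_\eta .
\]

The function $\Gamma$ satisfies $\Gamma(s/\delta)=\Gamma(s)+2KK_1\tilde\psi(s)$. By \eqref{eq:Y}, both weights are therefore at least $e^{-p/100}e^{-p\Gamma(s/\delta)}$ at the end of a step. The change of units divides $s$ by $\delta$, divides $\theta$ by $G^2$, and multiplies $Z$ by $\delta^{1/4}$. So the value of $\mathcal L$ at the start of the next step is at most
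\[
\Big(\frac{2.5\,e^{0.03}}{3.9}\Big)^p\mathcal L(0)+C_\eta\le(0.7)^p\mathcal L(0)+C_\eta .
\]
Initially $\mathcal L\le1$. This proves the first assertion.

For the second, we take $j=2$ and $\Omega=(1+s)^{-\beta}$ in \eqref{eq:Lj}. Since $5<(5/2)^2$, we have $\beta>1-2/p$. So $\Omega$ is bounded in $L^{p/(p-2)}(\mathrm ds)$. We also know that $|\Pi|\le CN$ and $\|Q_1\|_{L^p(\mathrm ds)}\le C_\eta N^2$. H\"older's inequality, \eqref{eq:Q2} and integration in time complete the proof.
\end{proof}

By H\"older's inequality, Lemma~\ref{lem:temp} gives
\begin{equation}\label{eq:Hn}
H_n\le C_\eta(5/2)^nm_n,\qquad \int_{\cC_n}\xi^\sharp\dd s\le C_\eta(5/2)^nm_n^{1/4}\qquad(n\ge-k).
\end{equation}
Hence we can choose $n_0\ge1/\eta$, depending only on $c_v$, $K$ and $\eta$, such that
\begin{equation}\label{eq:n0}
H_n\le\eta\,3^{n_+}m_n\quad(|n|\ge n_0),\qquad \int_{\cC_{n_0}}\xi^\sharp\dd s\le\eta .
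\end{equation}
We set $k_0=n_0+2$. In the remaining cells, heat conduction is negligible and the rings stay thin and cold. To state this, put
\[
\chi_n=\int_{\cR_n}\xi\dd s,\qquad \vartheta_n=\frac1{3^{n_+}m_n}\int_{\cR_n}\theta\dd s .
\]

\begin{lemma}\label{lem:thin}
Let $\eps_0$ be small in terms of $K$ and $\eta$, and let $|n|\le n_0$. For $I=\cR_n$ and for $I=\cC_n$ we have
\begin{gather}
\Big|c_v\int_I\theta\dd s\,\Big|_0^t-\int_0^t\!\!\int_I\big(v\Sigma^2+(\Sigma-2w)\theta\big)\dd s\dd t'\Big|\le\eta m_n,\label{eq:balance}\\
\int_I\theta(t)\dd s\le\big(1.01+C_K3^{-|n|}\big)\int_I\theta(0)\dd s+C_K\Big(\int_0^t\!\!\int_Iv\Sigma^2\dd s\dd t'+\eta m_n\Big).\label{eq:balance2}
\end{gather}
Moreover, $\chi_n+\vartheta_n\le C_K^{1+|n|}\eta$.
\end{lemma}
\begin{proof}
Consider the integrated heat flux $\Phi=\kappa\int_0^t\theta_s/\xi\dd t'$ on $[s_{n_0+1},s_{-n_0}]$. On this interval, Lemma~\ref{lem:temp} gives $\|\Phi\|_{L^2}\le C_\eta\sqrt\kappa$. Together with \eqref{eq:theta} and $v\le C_\eta(1+Z)$, it also gives $\|\Phi_s\|_{L^2}\le C_\eta$. Hence $|\Phi|\le C_\eta\kappa^{1/4}$. Also $\zeta u^2\le C_\eta\kappa$ there. Integrating \eqref{eq:theta} over $I\times(0,t)$ now gives \eqref{eq:balance} for small $\eps_0$.

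On $\cC_n$ we have $\Sigma-2w=-F^0\mathbf 1_{\{n>0\}}+O(3^{-|n|}N)$. Thus \eqref{eq:balance} is a linear integral equation for $\int_I\theta\dd s$, with a bounded error. Its integrating factor over any time interval is at most $\exp(\frac1{200}+C_K3^{-|n|})$. This gives \eqref{eq:balance2}.

By \eqref{eq:lag} and Lemma~\ref{lem:point},
\[
\dot\chi_n\le C3^{-|n|}N(\chi_n+\vartheta_n),\qquad \int_{\cR_n}v\Sigma^2\dd s\le Cm_nN^2\chi_n .
\]
Let $\mathcal T_n=\chi_n(0)+\vartheta_n(0)+\eta$. By \eqref{eq:balance2} and Gronwall's inequality, $\chi_n+\vartheta_n\le C_K\mathcal T_n$ during the step. Substituting this back, we get
\[
\chi_n(t)\le\chi_n(0)+C_K3^{-n_+}\mathcal T_n,\qquad \vartheta_n(t)\le1.01\,\vartheta_n(0)+C_K3^{-n_+}\mathcal T_n .
\]
In the next step the same ring has index $n-1$. The change of units preserves $\chi$ and multiplies $\vartheta$ by at most $3/3.9$. So the new value of $\mathcal T$ is at most $(1+C_K3^{-n_+})\mathcal T_n$.

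We follow a given ring from the step in which its index is $n_0$, or from step $k_0$ if its index is already smaller there. At that moment $\mathcal T\le C_K\eta$, by \eqref{eq:n0} and Lemma~\ref{lem:density}, or by the choice of the data. The product $\prod_{i>0}(1+C_K3^{-i})$ converges, and the last assertion follows.
\end{proof}

We can now improve \eqref{eq:Y}.

\begin{lemma}\label{lem:flux}
There is $K=K(c_v)$ such that, for all small $\eta$ and then all small $\eps_0$,
\[
Y(t)+\int_0^tN^2\dd t'\le K .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:lag}, $(vF)_t=(r^2F_s)_s+(u^2)_s-\theta_t$. We multiply by $F$ and use \eqref{eq:theta}, \eqref{eq:alg} and $v_t=vF+\theta$. This gives
\begin{align*}
&\frac12Y'+\int u_t^2\dd s+\Big(\frac12+\frac1{c_v}\Big)\int\theta F^2\dd s\\
&\qquad\le C\int\big(v(|F|+|w|)^3+\theta|F||w|\big)\dd s+\frac\kappa{c_v}\int\frac{F_s\theta_s}\xi\dd s .
\end{align*}
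The term $\theta F^2$ has a favourable sign, so
\begin{equation}\label{eq:Y1}
Y'+\frac32\int u_t^2\dd s\le C\int\big(v(|F|+|w|)^3+\theta w^2\big)\dd s+C\kappa^2\int\rho\frac{\theta_s^2}\xi\dd s .
\end{equation}
By \eqref{eq:rho} and Lemmas~\ref{lem:point} and~\ref{lem:temp}, the time integral of the last term is at most $C_\eta\kappa\le1$.

Let $n>-k$ and $\tilde Y_n=9^{|n|}+Y_n$. By \eqref{eq:u},
\[
\int_{\cC_n}v(F^2+w^2)\dd s\le C\tilde Y_n,\qquad \int_{\cC_n}\theta w^2\dd s\le Cq^{|n|/2}\tilde Y_n .
\]
By \eqref{eq:point}, the cubic term on $\cC_n$ is at most $Cq^{|n|/2}N\tilde Y_n$ if $n\le0$. If $n>0$, it is at most
\[
C\min\{N\tilde Y_n,\ q^{2n}N^3\}\le Cq^{n/2}N^{3/2}\tilde Y_n .
\]
The exterior region contributes at most $Cq^{k/2}(9^k+K)N$. This is at most $N$ for small $\eta$, since $k\ge1/\eta$. Put $\hat Y=\sum_{n>-k}q^{|n|/2}Y_n$. Young's inequality in \eqref{eq:Y1} gives
\begin{equation}\label{eq:Y2}
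Y(t)+\int_0^tN^2\dd t'\le Y(0)+C+C\int_0^t\hat Y^4\dd t' .
\end{equation}

To estimate $\hat Y$, let $\bar F_n=F(s_{n+1},t)$. On $\cR_{n+1}\cup\cC_n$ we have $|F-\bar F_n|\le C\sqrt{m_n}N/a_n$. On $\cG_n$ the same bound holds with an additional factor $\sqrt\eta$. Hence Lemma~\ref{lem:thin} gives, for $|n|<n_0$,
\begin{equation}\label{eq:osc}
\int_{\cR_{n+1}\cup\cC_n}(v+\theta)|F-\bar F_n|^2\dd s\le C_{K,n}\,\eta N^2 .
\end{equation}
Let $\varphi_n$ be the continuous function supported in $\cR_{n+1}\cup\cC_n$ which equals one on $\cG_n$ and is affine on each of the two rings. By \eqref{eq:state},
\begin{equation}\label{eq:An}
A_n=\int\varphi_nv\dd s,\qquad \dot A_n=A_n\bar F_n+\int\varphi_n\big(\theta+v(F-\bar F_n)\big)\dd s .
\end{equation}
By \eqref{eq:B}, $A_n\asymp a_n^2$ and $|\dot A_n|+H_n+H_{n+1}\le C3^{|n|}a_n$. Therefore \eqref{eq:osc} and \eqref{eq:An} give $Y_n\le C9^{|n|}+C_{K,n}\eta N^2$. We also have $Y_n\le2K$. Thus, for $j<n_0$,
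\[
\hat Y\le C+CKq^{j/2}+\min\{CK,\ C_{K,j}\eta N^2\}.
\]
We choose $j$ large and then $\eta$ small, in terms of $K$. By \eqref{eq:Y}, the right side of \eqref{eq:Y2} is then at most $Y(0)+C_1$, where $C_1$ depends only on $c_v$.

Enlarging $C_1$, we have $Y(0)\le C_1$ in step $k_0$. The change of units divides $Y$ by $G^2>2$, so $Y(0)\le C_1$ in every step. We take $K=2C_1$.
\end{proof}

From now on $K$ is fixed. The following bounds are used to continue the solution and to compare two solutions.

\begin{lemma}\label{lem:cont}
In the original units, up to the time $T_k+\tau_kt^\dagger$, we have $r\asymp r_0$, $\xi\asymp\xi_0$, and $u$ is bounded. Moreover,
\[
\mathcal M(t):=1+\|F\|_\infty+\|w\|_\infty+\|\sqrt\rho\,\theta\|_\infty+\|\Sigma/\sqrt\rho\|_\infty
\]
is bounded in $L^2(\mathrm dt)$, and so is $\|\Div u\|_\infty$. The constants may depend on $k$ and $\kappa$, but not on $t^\dagger$ or $\Lambda_{k_0}$.
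\end{lemma}
\begin{proof}
It suffices to consider one step. Lemma~\ref{lem:point} bounds $u$, $F$ and $w$. Since $\theta\le C$ at some point of $\cC_0$, we have
\[
\theta\le C+C(1+|\log r|)^{1/2}\Big(\int\frac{\theta_s^2}\xi\dd s\Big)^{1/2}.
\]
The function $\omega^2(1+|\log r|)$ is bounded. So \eqref{eq:rho} and Lemma~\ref{lem:temp} bound $\|\sqrt\rho\,\theta\|_\infty$, and hence $\|P\|_\infty$, in $L^2(\mathrm dt)$. Now $(\log r)_t=w$ and $(\log\xi)_t=\Sigma+P$ give $r\asymp r_0$ and $\xi\asymp\xi_0$. Thus $\rho\asymp d/r^2$, and \eqref{eq:Sigma} bounds $\Sigma/\sqrt\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Suppose that \eqref{eq:B} and \eqref{eq:Y} hold on $[0,t^\dagger]$, and that \eqref{eq:S} does not hold before $t^\dagger$. We claim that, for small $\eta$, the conclusions of Proposition~\ref{prop:chain} hold for the state \eqref{eq:state}.

\emph{Distant cells.} By \eqref{eq:point}, $|\ddt\log y_n|\le C\delta^{|n|/3}N$. For $n>0$, \eqref{eq:ru} and \eqref{eq:point} give
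\begin{equation}\label{eq:zn}
|\dot a_n|+|z_n|\le C,\qquad |z_n|\le C\sqrt{m_n}\,N .
\end{equation}
For every $n$,
\begin{equation}\label{eq:an}
m_n(a_n\ddot a_n+\dot a_n^2)=\int_{\cR_n}(u^2+ru_t)\dd s .
\end{equation}
For $n<0$ this gives $|\ddot a_n|\le C9^{|n|}/a_n+N/\sqrt{m_n}\le C\delta^{|n|/3}N$.

The integral of $v\Sigma^2$ over $\cC_n\times(0,t^\dagger)$ is at most $Cm_n$ if $n>0$, and at most $C9^{|n|}$ if $n<0$. We use \eqref{eq:balance2} for $|n|<n_0$ and \eqref{eq:n0} for $|n|\ge n_0$. We find $n_1=n_1(c_v)$ such that, for small $\eta$,
\[
c_vH_n\le1.2\cdot3^nq\,m_{n+1}\quad(n>n_1),\qquad H_n\le1.2\,m_n\quad(n<-n_1).
\]
After enlarging $n_1$, these estimates give \eqref{eq:B} strictly for $|n|>n_1$. If $G^2>3.9$, they also give the corresponding inequalities of \eqref{eq:A} strictly for the renormalized state.

\emph{The remaining cells.} Only finitely many inequalities are left. Suppose that one of them fails along a sequence $\eta\to0$, where $\eps_0$ is as small as the preceding lemmas require. The step $k$ and the time $t^\dagger$ may vary along the sequence, and $k\to\infty$.

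Fix $n$. By Lemma~\ref{lem:thin} and $(ru)_s=vF+\theta$, the differences $r-a_n$ and $u-\dot a_n$ tend to zero uniformly on $\cR_n$. By \eqref{eq:an} and \eqref{eq:point}, $\ddot a_n$ and $\bar F_n$ are bounded in $L^2(\mathrm dt)$. By \eqref{eq:balance}, $H_n$ is within $o(1)$ of a bounded sequence in $H^1(\mathrm dt)$. So along a subsequence $t^\dagger$ converges, and for every $n$ the functions $a_n,\dot a_n,H_n$ converge uniformly.

By \eqref{eq:osc} and \eqref{eq:An}, $\bar F_n\to F_n=(\dot A_n-H_n)/A_n$ in $L^2(\mathrm dt)$. Also
\[
\int_{\cR_n}ru_t\dd s=\int_{\cR_n}r^2F_s\dd s\longrightarrow a_n^2(F_{n-1}-F_n)\quad\text{in }L^2(\mathrm dt).
\]
By \eqref{eq:alg} and \eqref{eq:osc},
\[
\int_{\cC_n}\big(v\Sigma^2+(\Sigma-2w)\theta\big)\dd s\longrightarrow F_n\dot A_n-2(\dot a_n^2-\dot a_{n+1}^2)\quad\text{in }L^1(\mathrm dt).
\]
In view of \eqref{eq:an} and \eqref{eq:balance}, the limit solves \eqref{eq:chain}. It starts from an admissible state and satisfies \eqref{eq:B}. By \eqref{eq:zn}, it has $\sup_{n\ge1}X_n<\infty$.

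The limit cannot satisfy \eqref{eq:S} before its final time. Otherwise we apply Proposition~\ref{prop:chain} up to the first such time. By \eqref{eq:E}, both inequalities in \eqref{eq:S} are strict just afterwards. The approximating solutions would then satisfy \eqref{eq:S} before $t^\dagger$.

Thus Proposition~\ref{prop:chain} applies to the limit on the whole interval. Its strict inequalities pass to the approximating solutions, which is a contradiction. The equality $y_0=1-q$ in \eqref{eq:E} holds because $\dot a_1(t^\dagger)<-1$ and $t^\dagger$ is the first time at which \eqref{eq:S} holds. This proves the claim. We now fix $\eta$, and with it $k_0$ and $\eps_0$.

\emph{Continuation.} Let $t^\dagger\le2L$ be the supremum of the times up to which the solution exists, \eqref{eq:B} and \eqref{eq:Y} hold, and \eqref{eq:S} has not occurred. By Lemmas~\ref{lem:cont} and~\ref{lem:local}, the solution exists beyond $t^\dagger$. By the claim and Lemma~\ref{lem:flux}, the inequalities \eqref{eq:B} and \eqref{eq:Y} are strict at $t^\dagger$.

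They persist for a short time, uniformly in $n$. Indeed, by \eqref{eq:class}, $u$ is bounded, $\theta$ is bounded in $L^p(\rho\dd x)$, and $\nabla u\in L^2(\mathrm dt;C^{1/2})$ on a slightly longer interval. On this interval, as $n\to\infty$, we have $\dot a_n=O(1)$ and $H_n=O((5/2)^nm_n)$, and the variation of $\log y_n$ is $O(q^{n/2})$. So all but finitely many of the inequalities hold automatically. The others persist by continuity. Hence \eqref{eq:S} holds at $t^\dagger$, and the claim completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:five}
It remains to choose the parameter in \eqref{eq:u0} so that every step starts from an admissible state.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c_*$ so large that Sections~\ref{sec:three} and~\ref{sec:four} apply, that $\alpha>\ell$ in \eqref{eq:alpha}, and that $\delta^{-1/\ell}\ge5$. The data constructed in Section~\ref{sec:four} then satisfy (i).

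Let $\Lambda_k$ be the value of $a_0$ at the start of step $k$. We construct compact intervals $W=I_{k_0}\supset I_{k_0+1}\supset\cdots$ with the following two properties.
\begin{itemize}
\item For $\Lambda_{k_0}\in I_k$, all steps before step $k$ are complete, and step $k$ starts from an admissible state.
\item $T_k$, $V_k$ and $\Lambda_k$ are continuous functions of $\Lambda_{k_0}\in I_k$, and $\Lambda_k$ maps $I_k$ onto $W$.
\end{itemize}

Suppose that $I_k$ is given. By Proposition~\ref{prop:step}, step $k$ is complete for all parameters in $I_k$. Consider a convergent sequence of such parameters. By Lemma~\ref{lem:cont} and Proposition~\ref{prop:stab}, the functions $a_n$ and $\dot a_n$ converge uniformly, up to the smaller of $T_{k+1}$ and a fixed time slightly beyond the value of $T_{k+1}$ for the limit parameter. Condition \eqref{eq:S} is closed, and by \eqref{eq:E} it holds strictly just after the end of the step. Hence $T_{k+1}$ is continuous on $I_k$, and so are $V_{k+1}$ and $\Lambda_{k+1}$.

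By \eqref{eq:E}, we have $\Lambda_{k+1}>L+1$ where $\Lambda_k=L-1$, and $\Lambda_{k+1}<L-1$ where $\Lambda_k=L+1$. So $\Lambda_{k+1}$ maps some compact interval $I_{k+1}\subset I_k$ onto $W$. On this interval, step $k+1$ starts from an admissible state by Proposition~\ref{prop:step}.

Choose $\Lambda_{k_0}\in\bigcap_kI_k$. Then all steps are complete. Step $k$ has length between $\frac12L\tau_k$ and $2L\tau_k$. Hence $T_k$ increases to a finite limit $T_*$, and
\[
T_*-t\asymp\tau_k\quad(T_k\le t\le T_{k+1}),\qquad 1.98<V_{k+1}/V_k<2.02 .
\]

We now read off the size of the solution in the units of step $k$. By \eqref{eq:rho}, $\|\rho\|_\infty\le C_\eta$. The mean density in the disc $\{s\le1\}$ is at least $1/C$. We have $\|u\|_\infty\ge|\dot a_0|\ge\frac34$. By Lemma~\ref{lem:temp}, $\Theta\le C_\eta s^{1-1/p}$. Since $2.2<5/2$, \eqref{eq:B} and \eqref{eq:ru} then give $\|u\|_\infty\le C_\eta$. By \eqref{eq:E}, $\|\theta\|_\infty\ge1/C$ at some time in the step.

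Returning to the original units by \eqref{eq:scaling}, we obtain
\[
\|\rho(t)\|_\infty\asymp\frac1{\tau_kV_k^2},\qquad \|u(t)\|_\infty\asymp V_k\qquad(T_k\le t\le T_{k+1}),
\]
and $\sup_{[T_k,T_{k+1}]}\|\theta\|_\infty\ge V_k^2/C$. Here $V_k\to\infty$ and $V_k^2\le C5^{k-k_0}\le C\tau_k^{-1/\ell}$. The inequality $\rho\le C_\eta s/r^2$ does not depend on the units, so $\rho\le C|x|^{-2}$. Since the density is unbounded as $t\to T_*$, this time is maximal. This proves (ii) and (iii).

Finally, a change of units \eqref{eq:scaling} gives the data any prescribed positive mass and energy, and it preserves (i)--(iii).
\end{proof}

\appendix
\section{Continuous dependence on the initial velocity}\label{app}

\begin{proposition}\label{prop:stab}
Let $(r,u,\theta)$ and $(\bar r,\bar u,\bar\theta)$ be two radial strong solutions on $[0,T]$ with the same $\rho_0$ and $\theta_0$. Suppose that both satisfy the bounds of Lemma~\ref{lem:cont}. Then
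\[
\sup_{0\le t\le T}\|(u-\bar u)(t)\|_{L^2(\mathrm ds)}\le C\|(u-\bar u)(0)\|_{L^2(\mathrm ds)} .
\]
Here $C$ depends only on the coefficients, on $\|\rho_0\|_\infty$, on those bounds, and on upper bounds for $T$ and $\int_0^Tt\|\nabla\bar\theta\|_\infty^2\dd t$. The last integral is finite by \eqref{eq:class}.
\end{proposition}
\begin{proof}
We write \eqref{eq:lag} and \eqref{eq:theta} in the form
\begin{align}
u_t&=\Big(\frac{u_s}\xi\Big)_s-\xi u-\Big(\frac\theta{r\xi}\Big)_s+\frac\theta r,\label{eq:app1}\\
c_v\theta_t&=\kappa\Big(\frac{\theta_s}\xi\Big)_s+2\zeta(u^2)_s+\xi\Big(\frac{u_s}\xi-u\Big)^2-\frac\theta r\Big(\frac{u_s}\xi+u\Big).\label{eq:app2}
\end{align}
A hat denotes the difference of the two solutions, and $\mathcal M$ is the sum of their functions from Lemma~\ref{lem:cont}. Let $\|\cdot\|$ be the norm of $L^2(\mathrm ds)$, let $v_0=1/\rho_0$, and put
\[
\mathsf D\varphi=\frac1{r_0}\Big(\frac{|\varphi_s|}{\xi_0}+|\varphi|\Big),\qquad
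\|\varphi\|_*^2=\int\Big(\frac{\varphi_s^2}{\xi_0}+\xi_0\varphi^2\Big)\dd s\asymp\int v_0(\mathsf D\varphi)^2\dd s .
\]
Then
\[
\frac{|\hat r|}{r_0}+\frac{|\hat\xi|}{\xi_0}\le C\,\mathsf D\hat r,\qquad \|\hat r(t)\|_*^2\le t\int_0^t\|\hat u\|_*^2\dd t' .
\]
Both solutions satisfy $\mathsf Du+\sqrt{\rho_0}\,\theta\le C\mathcal M$ and
\[
\frac1r\Big|\frac{u_s}\xi-u\Big|=|\Sigma+P|\le C\sqrt{\rho_0}\,\mathcal M .
\]

Multiplying the difference of the equations \eqref{eq:app1} by $\hat u$ gives
\begin{equation}\label{eq:app3}
\ddt\|\hat u\|^2+C^{-1}\|\hat u\|_*^2\le C\mathcal M^2\|\hat r\|_*^2+C\|\hat\theta\|^2 .
\end{equation}
The difference of the last two terms in \eqref{eq:app2} is bounded by
\[
C\mathcal M\sqrt{v_0}\,(\mathsf D\hat u+\mathcal M\,\mathsf D\hat r)+C\mathcal M|\hat\theta| .
\]
We multiply the difference of the equations \eqref{eq:app2} by $\hat\theta$ and integrate by parts. The first two terms on the right give the dissipation $\kappa\int\hat\theta_s^2/\xi\dd s$ and an error of at most
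\[
C\big(\|\nabla\bar\theta\|_\infty\|\hat r\|_*+\|\hat u\|_*\big)\Big(\int\frac{\hat\theta_s^2}{\xi_0}\dd s\Big)^{1/2}.
\]
By Young's inequality,
\begin{equation}\label{eq:app4}
\ddt\|\hat\theta\|^2\le C\|\hat u\|_*^2+C\big(\mathcal M^2+\|\nabla\bar\theta\|_\infty^2\big)\|\hat r\|_*^2+C\mathcal M^2\|\hat\theta\|^2 .
\end{equation}
We add a small multiple of \eqref{eq:app4} to \eqref{eq:app3}. For a small constant $\eps>0$, the quantity
\[
\mathcal D=\|\hat u\|^2+\eps\|\hat\theta\|^2+\eps\int_0^t\|\hat u\|_*^2\dd t'
\]
then satisfies $\mathcal D'\le C(\mathcal M^2+t\|\nabla\bar\theta\|_\infty^2)\mathcal D$. Gronwall's inequality completes the proof.
\end{proof}

\end{document}
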